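\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\tBP}[1]{BP\langle #1\rangle}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\title[THH of truncated Brown--Peterson spectra at all heights]{Topological Hochschild homology of truncated Brown--Peterson spectra at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

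\begin{document}

\begin{abstract}
Let $B$ be an $E_3$ form of $\tBP{n}$, at any prime and height. We compute $\THH_*(B;k(m))$ for all $0\le m\le n$, proving a conjecture of Angelini-Knoll, Culver and H\"oning. We then show that $\THH_*(B)$ is the sum of the algebra of differential forms generated by the differentials of the logarithm coefficients and a torsion module, whose order we find in every degree. When $B$ is an $E_3$-$\MU$-algebra, we identify the whole module $\THH_*(B)$ with the cohomology of an explicit complex built from the formal group law.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Topological Hochschild homology is the starting point for trace methods in algebraic K-theory, and the truncated Brown--Peterson spectra $\tBP{n}$ are the basic connective examples at chromatic height $n$. Hahn and Wilson \cite{HW} constructed $E_3$ forms of $\tBP{n}$ at all primes and heights and proved redshift for them. The groups $\THH_*(\tBP{n})$, however, have been known only for $n\le1$. The case $n=0$ is due to B\"okstedt \cite{Bok}. The case $n=1$ is due to Angeltveit, Hill and Lawson \cite{AHL}, building on McClure and Staffeldt \cite{MS}.

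For $n\ge2$ there are computations with coefficients. Let $B$ be an $E_3$ form of $\tBP{n}$. Angelini-Knoll, Culver and H\"oning \cite{ACH} computed $\THH_*(B;H\Z_{(p)})$, assuming at odd primes that a certain error term vanishes. For $n=2$ they computed $\THH_*(B;k(2))$, and $\THH_*(B;k(1))$ at odd primes. They also conjectured a formula for $\THH_*(B;k(m))$ for all $1\le m\le n$. More recently, Angelini-Knoll and Chaminadour \cite{AC} computed $\THH_*(\tBP{2};\tBP{1})$ for $E_3$-$\MU$-algebra forms, under the same assumption on the error term.

We prove three results. First, the conjecture holds and the error term always vanishes.

\begin{thm*}[Theorems \ref{thm:HZ} and \ref{thm:km}]
Let $B$ be an $E_3$ form of $\tBP{n}$ at any prime, and let $0\le m\le n$, with $k(0)=H\Z_{(p)}$. There is an isomorphism of $k(m)_*$-modules
\[ \THH_*(B;k(m))\cong E(\lambda_1,\dots,\lambda_{n-m})\otimes\bigl(k(m)_*\oplus T^n_m\bigr), \]
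where $T_m^n$ is the torsion module given in \eqref{eq:T0} and \eqref{eq:Tm}.
\end{thm*}

In particular, the running assumption of \cite{AC} is always satisfied.

Second, we remove the coefficients. Let $R=\pi_*B=\Z_{(p)}[v_1,\dots,v_n]$, and let $\ell_j\in R\otimes\Q$ be the coefficient of $x^{p^j}$ in the logarithm of the formal group law of $B$. Define
\[ \Omega=\Omega^0\oplus\dots\oplus\Omega^n\ \subset\ \Omega^*_{R\otimes\Q/\Q} \]
to be the $R$-subalgebra of the de Rham algebra generated by $d\ell_1,d\ell_2,\dots$, graded so that $|d\ell_j|=2p^j-1$.

\begin{thm*}[Theorems \ref{thm:main} and \ref{thm:length}]
Let $B$ be an $E_3$ form of $\tBP{n}$ at any prime. There is an isomorphism of $R$-modules
\[ \THH_*(B)\cong\Omega\oplus T. \]
The module $T$ is $(p,v_1,\dots,v_n)$-power torsion and is concentrated in degrees congruent to $n+1$ modulo $2$. The orders of its groups are given by
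\[ \sum_t\log_p|T_t|\,z^{t+n+1}=\sum_{j>n}\frac{z^{2p^j}}{1-z^{2p^j}}\prod_{i=1}^n\frac{z^{2p^i}-z^{2p^j}}{1-z^{2p^i-2}}. \]
\end{thm*}

For $n=0$ this gives the orders of B\"okstedt's groups. For $n=1$ the module $\Omega^1$ is the torsion-free summand found in \cite{AHL}. For $n=2$ the even part of $\THH_*(B)$ is $R\oplus\Omega^2$ and the odd part is $\Omega^1\oplus T$. It also follows that $\THH_*(B[v_n^{-1}])$ is flat over $R[v_n^{-1}]$. Hence the splitting conjectured by Ausoni and Richter \cite{AuR} fails for these forms of $E(n)$ when $n\ge2$; see Corollary \ref{cor:En}.

Finally, we determine the module structure of $T$ under one further hypothesis.

\begin{thm*}[Theorem \ref{thm:complex}]
Let $B$ be an $E_3$-$\MU$-algebra form of $\tBP{n}$, with $n\ge1$. Then $\THH_*(B)$ is isomorphic as an $R$-module to the cohomology of the Koszul complex \eqref{eq:complex}, which depends only on the formal group law of $B$.
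\end{thm*}

This covers the forms of \cite{HW}. It also covers all $E_4$ forms, such as $\mathrm{tmf}_1(3)$ and $\mathrm{taf}^D$, since these admit an $E_3$-$\MU$-algebra structure by \cite{BM} (see the introduction of \cite{HW}). We do not know whether it extends to all $E_3$ forms, and we do not give a closed list of relations for $T$ like the one in \cite{AHL}.

We now outline the proofs and their sources. With $k(m)$ coefficients we follow \cite{MS} and \cite{ACH} in forcing Bockstein differentials from a periodic computation. At large heights, degrees alone leave many possible differentials. We exclude them by showing that the spectral sequence is one of Hopf algebras, a method going back to Browder \cite{Bro} and used for the B\"okstedt spectral sequence in \cite{AnR}. Without coefficients we use descent along $\THH(\MU)\to\MU$. This descent was studied modulo $(p,\dots,v_n)$ in \cite{HW} and integrally for $ku$ by Lee \cite{Lee}. It is closely related to the even filtration \cite{HRW}, and Cranford \cite{Cra} describes its special fiber in terms of Witt vectors. The new step is to filter the descent complex by Koszul complexes and apply a depth argument in the style of Peskine and Szpiro \cite{PS}. Depth determines the cohomology in degrees at most $n$, and the special fiber shows that there is none above degree $n+1$.

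\subsubsection*{Conventions}
Everything is localized at $p$. We write $E$, $P$ and $\Gamma$ for exterior, polynomial and divided power algebras, $\Lambda^q$ for exterior powers, and $P_r(x)=P(x)/(x^r)$. We use the Hazewinkel generators $v_i$, which agree with the Araki generators modulo $p$. Throughout,
\[ v_0=p,\quad \fm=(v_0,\dots,v_n)\subset R,\quad S=\MU_*,\quad X=\THH(B),\quad A=\THH(\MU). \]

\section{Topological Hochschild homology mod $(p,\dots,v_n)$}

We recall the computation with $H\F_p$ coefficients and equip it with a coproduct. As a first application we show that the error term of \cite{ACH} vanishes.

\subsection{Forms of $\tBP{n}$}

\begin{defn}[\cite{ACH}]
An $E_3$ form of $\tBP{n}$ is an $E_3$ ring spectrum $B$ with a complex orientation $\MU\to B$ such that $\Z_{(p)}[v_1,\dots,v_n]\to\pi_*B$ is an isomorphism.
\end{defn}

By \cite[Theorem 1.2]{CM} the orientation lifts to an $E_2$ map, which we fix. By \cite{BFV}, $X$ is an $E_2$ ring spectrum, $B\to X$ is an $E_2$ map, and $A\to X$ is a ring map. For a $B$-module $M$ we have $\THH(B;M)=M\wedge_BX$. As in \cite[\S3.1]{ACH}, $k(m)$ denotes an $E_1$ $B$-algebra with homotopy ring $R/(v_i:i\ne m)$.

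The spectrum $\THH(B;H\F_p)$ is the bar construction on the augmented $H\F_p$-algebra $H\F_p\wedge B$. By \cite[Proposition 2.9]{ACH}, which builds on \cite{AnR},
\begin{equation}\label{eq:Fp}
\THH_*(B;H\F_p)\cong E(\lambda_1,\dots,\lambda_{n+1})\otimes P(\mu),\qquad |\lambda_i|=2p^i-1,\quad|\mu|=2p^{n+1}.
\end{equation}
Here $\lambda_i$ and $\mu$ are the suspensions of $\bar\xi_i$ and $\bar\tau_{n+1}$ in $H_*(B;\F_p)$ for odd $p$, and of $\bar\xi_i^2$ and $\bar\xi_{n+2}$ for $p=2$.

We also need $\pi_*A$, for which see \cite{MS,Rog}. Put $N=\MU\wedge\MU$, so that $\pi_*N=S[b_1,b_2,\dots]$. Let $F$ be the module of indecomposables of $\pi_*N\to S$. It is free over $S$ on the $b_k$, and $d=\eta_R-\eta_L\colon S\to F$ is a derivation that identifies $F\otimes\Q$ with $\Omega^1_{S\otimes\Q/\Q}$. Write $\log(x)=\sum_{k\ge0}a_kx^{k+1}$ and $\ell_j=a_{p^j-1}$. Linearizing the identity $(\eta_R\log)(\sum b_kx^{k+1})=\log(x)$ gives
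\begin{equation}\label{eq:dlog}
\sum_{k\ge1}da_k\,x^{k+1}=-\log'(x)\sum_{k\ge1}b_kx^{k+1}.
\end{equation}
Since $\log'(x)$ has coefficients in $S$, the $da_k$ form a basis of $F$. The element $d\ell_j$ is the class of $t_j\in BP_*BP$. The K\"unneth spectral sequence for $A=\MU\wedge_N\MU$ gives $\pi_*A=\Lambda^*_SF$, where $da_k$ is a suspension class of degree $2k+1$. The natural operator $\sigma\colon\pi_*\MU\to\pi_{*+1}A$ is $d$.

\subsection{The coproduct}

Put $Q=B\wedge B^{\op}$. Since $B$ is $E_3$, multiplication is an $E_2$ map $\varphi\colon Q\to B$, and
\begin{equation}\label{eq:bar}
X\simeq B\wedge_QB
\end{equation}
as a left $B$-module, with both $Q$-module structures restricted along $\varphi$. Indeed, for an $E_2$ ring the two module structures that define $\THH$ differ by the automorphism of the $E_1$ ring $B$ given by a full turn of the direction of multiplication. For an $E_3$ ring this loop of directions contracts in $S^2$.

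\begin{lem}\label{lem:hopf}
\begin{enumerate}
\item The algebra \eqref{eq:Fp} is a Hopf algebra whose primitives are spanned by the $\lambda_i$ and the $\mu^{p^j}$. The Browder bracket of two primitives is primitive.
\item The ring map $\pi_*A\to\THH_*(B;H\F_p)$ sends $d\ell_i$ to $\lambda_i$, up to a unit, for $i\le n+1$. It sends every other $da_k$ to zero.
\item The coproduct is induced by a $B$-module map $\psi\colon X\to X\wedge_BX$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bar construction is a symmetric monoidal functor from augmented associative $H\F_p$-algebras to coalgebras, and $H\F_p\wedge B$ is an $E_2$ algebra in its source. So the coproduct on $\THH(B;H\F_p)$ is an $E_2$ map. Suspension classes are primitive, which determines the Hopf algebra and its primitives. In a tensor product of $E_2$ algebras, classes from different factors have bracket zero. This proves the last assertion.

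(2) The image of $da_k$ is a suspension class, hence a primitive of degree $2k+1$. It vanishes unless $k=p^i-1$ with $i\le n+1$. In that case we use that $t_i$ maps to $\bar\xi_i$ for odd $p$ and to $\bar\xi_i^2$ for $p=2$ \cite{Zah}.

(3) Inserting the unit in \eqref{eq:bar} gives
\[ \psi\colon B\wedge_QB\longrightarrow B\wedge_QB\wedge_QB\simeq X\wedge_BX. \]
The last term is at first a tensor product of bimodules. However, $B$ is an algebra in the monoidal category of $Q$-modules, and $\varphi$ has an $E_2$ section $B\to Q$. Both $B$-actions on $X$ are restricted from its $Q$-module structure along this section. So the last term is also the tensor product in the monoidal category of $B$-modules. The maps $Q\to H\F_p\wedge B$ and $B\to H\F_p$ identify $H\F_p\wedge_B\psi$ with the coproduct of the bar construction.
\end{proof}

We normalize $\lambda_i$ to be the image of $d\ell_i$.

\subsection{The error term}

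For odd $p$, the error term of \cite{ACH} is, up to a unit, the sum of Browder brackets
\begin{equation}\label{eq:error}
\sum_{j=1}^{(p-1)/2}j\,[\lambda_{n+1}\mu^{j-1},\lambda_{n+1}\mu^{p-j-1}]\ \in\ \THH_*(B;H\F_p).
\end{equation}

\begin{thm}\label{thm:HZ}
The class \eqref{eq:error} is zero. Consequently, for every $E_3$ form at every prime, $\THH_*(B;H\Z_{(p)})\cong E(\lambda_1,\dots,\lambda_n)\otimes(\Z_{(p)}\oplus T^n_0)$, where
\begin{equation}\label{eq:T0}
T^n_0=\bigoplus_{s\ge1}\ \bigoplus_{\substack{i\ge1\\ p\nmid i}}\Z/p^s\{\lambda_{n+1}\mu^{ip^{s-1}-1}\}.
\end{equation}
\end{thm}

\begin{proof}
The brackets $[\lambda_{n+1},\lambda_{n+1}]$, $[\lambda_{n+1},\mu]$ and $[\mu,\mu]$ are primitive, of degrees $4p^{n+1}-1$, $4p^{n+1}$ and $4p^{n+1}+1$. For odd $p$ there are no nonzero primitives in these degrees. The bracket is a derivation in each variable, so it vanishes on $E(\lambda_{n+1})\otimes P(\mu)$. The stated isomorphism is \cite[Theorem 3.8]{ACH}, whose only hypothesis on an $E_3$ form is the vanishing of \eqref{eq:error} at odd primes.
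\end{proof}

\section{Periodic topological Hochschild homology}

In this section we construct a filtration of $X$ whose associated graded object is a sum of Koszul complexes. We first study these complexes, and then compute $\THH_*(B;K(m))$.

\subsection{Koszul complexes}

Let $I=\ker(S\to R)$. Choose polynomial generators $x_k\in S_{2k}$ with $x_{p^i-1}=v_i$ for $1\le i\le n$ and with all other $x_k$ in $I$. The latter form a basis of the $R$-module $G=I/I^2$. Put $F_R=R\otimes_SF$ and
\[ L=\operatorname{coker}(d\colon G\to F_R). \]
By Milnor's description of the generators of $S$,
\begin{equation}\label{eq:tri}
dx_k\equiv u_k\,da_k\mod S_{>0}\{da_i:i<k\},
\end{equation}
where $u_k$ is $p$ times a unit if $k+1$ is a power of $p$, and is a unit otherwise. So $L$ is generated by the $d\ell_j$. Moreover $L\otimes\Q=\Omega^1_{R\otimes\Q/\Q}$.

\begin{lem}\label{lem:fiber}
Let $R\to\kappa$ be a map to a field or graded field that does not annihilate $\fm$, and let $h$ be least with $v_h\ne0$ in $\kappa$. Then $G\otimes_R\kappa\to F_R\otimes_R\kappa$ is injective, and its cokernel has basis $d\ell_1,\dots,d\ell_{n-h}$.
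\end{lem}

\begin{proof}
Differentiating Hazewinkel's relation $p\ell_j=\sum_{i<j}\ell_iv_{j-i}^{p^i}$ gives, as in \cite{Rog},
\[ dv_j=p\,d\ell_j-\sum_{i=1}^{j-1}\Bigl(v_{j-i}^{p^i}\,d\ell_i+(p^i\ell_i)\,v_{j-i}^{p^i-1}\,dv_{j-i}\Bigr),\qquad p^i\ell_i\in S. \]
Work over $\kappa$. By induction on $j$, we have $dv_j=0$ for $1\le j\le h$. For $j>h$, the element $dv_j$ is a unit multiple of $d\ell_{j-h}$ plus a combination of the $d\ell_i$ with $i<j-h$.

Choose generators $x_k'$ of $S$ over $BP_*$, indexed by those $k$ for which $k+1$ is not a power of $p$. By \eqref{eq:tri} and the previous paragraph, the $dx'_k$ and the $dv_j$ with $j>h$ form a basis of $F_R\otimes_R\kappa$. The module $G$ has a basis consisting of elements $x'_k-g_k$ and $v_j-g'_j$ for $j>n$, where $g_k$ and $g_j'$ are polynomials in $v_1,\dots,v_n$. The differentials of these polynomials lie in the span of $dv_{h+1},\dots,dv_n$. So $G\otimes_R\kappa$ maps isomorphically onto a complement of this span, which is also the span of $d\ell_1,\dots,d\ell_{n-h}$.
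\end{proof}

For $q\ge0$, let $K_q$ be the Koszul complex of $d$,
\[ K_q=\bigl(\Gamma^qG\to\Gamma^{q-1}G\otimes_RF_R\to\dots\to\Lambda^qF_R\bigr), \]
placed in cohomological degrees $0,\dots,q$. Thus $H^q(K_q)=\Lambda^qL$. If a map of projective modules is split injective, its $q$th Koszul complex resolves the $q$th exterior power of the cokernel. This is because $\Gamma(y)\otimes E(e)$ with $\partial\gamma_a(y)=\gamma_{a-1}(y)e$ has cohomology only in degree zero, spanned by $1$.

\begin{prop}\label{prop:koszul}
\begin{enumerate}
\item For $0\le i\le n$, the complex $K_q[v_i^{-1}]$ has cohomology only in degree $q$. This cohomology is flat over $R[v_i^{-1}]$, and is zero if $q>n$.
\item If $w\le n$ and $w\ne q$, then $H^w(K_q)=0$.
\item If $q\le n$, then the natural map $\Lambda^qL\to\Omega^q$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Restrict $d\colon G\to F_R$ to the generators with index $k\le k_0$, where $k_0\ge p^n$. This is a map of finite free modules whose ranks differ by $n$. By Lemma \ref{lem:fiber} it is injective over every residue field of $R[v_i^{-1}]$. So over this ring it is split injective, with projective cokernel of rank $n$. Now pass to the colimit over $k_0$.

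(2) and (3). Let $\check C$ be the \v Cech complex $\bigoplus_iR[v_i^{-1}]\to\bigoplus_{i<j}R[(v_iv_j)^{-1}]\to\cdots$, starting in degree $0$. Since $v_0,\dots,v_n$ is a regular sequence, the fiber of $R\to\check C$ has cohomology only in degree $n+1$. Since $K_q$ consists of free modules in nonnegative degrees, it follows that
\[ H^w(K_q)\longrightarrow H^w(K_q\otimes_R\check C) \]
is injective for $w\le n$. By (1), the target is zero for $w<q$, and for $w=q$ it embeds in $\bigoplus_i\Lambda^qL[v_i^{-1}]$. This proves (2), and shows that $\Lambda^qL$ has no $p$-torsion for $q\le n$. Hence $\Lambda^qL$ embeds in its rationalization, where its image is $\Omega^q$.
\end{proof}

\subsection{A filtered model}

Let $\nu$ be the lax symmetric monoidal functor that sends a spectrum $Z$ to the tower $\tau_{\ge2*}Z$. In each filtered spectrum below, the $j$th stage is $2j$-connective. We say that $\pi_{2j+s}\gr^j$ has \emph{homological degree} $s$. The associated spectral sequences lie in the first quadrant and converge strongly.

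\begin{prop}\label{prop:model}
There are a filtered commutative ring $\tilde A$ with colimit $A$, an augmentation $\tilde A\to\nu\MU$, a filtered $(\nu B,\tilde A)$-bimodule $\tilde X$ with colimit $X$, and a map $\tilde A\to\tilde X$ of right $\tilde A$-modules lifting $A\to X$. On associated graded objects this map is the natural map
\[ \Lambda^*_SF\longrightarrow\Gamma^*G\otimes_R\Lambda^*F_R=\bigoplus_qK_q \]
of differential graded modules. Here $F$ has homological degree $1$ and $G$ has homological degree $2$.
\end{prop}

\begin{proof}
View $B$ as an algebra in the category of $E_1$ rings. There it is a $(B,\MU)$-bimodule. The right action makes $B$ an associative $\MU$-algebra, so $B$ is a left and a right module over $Q'=Q\wedge_N\MU=B\wedge_{\MU}B^{\op}$. The commuting left action makes $B$ a $(B,Q')$-bimodule. Hence $X=B\wedge_QB$ is a $(B,A)$-bimodule, the two actions being left and right multiplication in $X$.

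Apply $\nu$ to these structures, and set
\[ \tilde A=\nu\MU\wedge_{\nu N}\nu\MU,\qquad \tilde Q=\nu B\wedge_{\nu\MU}\nu N\wedge_{\nu\MU}\nu B^{\op},\qquad \tilde X=\nu B\wedge_{\tilde Q}\nu B. \]
Both copies of $\nu B$ in $\tilde X$ are modules over $\tilde Q\wedge_{\nu N}\nu\MU=\nu B\wedge_{\nu\MU}\nu B^{\op}$. This gives the required bimodule structure.

Passing to associated graded objects replaces $\nu\MU$, $\nu N$ and $\nu B$ by the discrete rings $S$, $S[b_i]$ and $R$, and smash products by derived tensor products. Resolve $S$ over $S[b_i]$ by $S[b_i]\otimes E(e_i)$, with $\partial e_i=b_i$. This gives $\gr\tilde A\simeq\Lambda^*_SF$. Similarly,
\[ \gr\tilde Q\simeq R[b_i]\otimes E(\xi_k),\qquad\partial\xi_k=\eta_R(x_k), \]
where $x_k$ runs through the generators in $I$. Write $\eta_R(x_k)=\sum_if_{ki}b_i$ in $R[b_i]$. Tate's resolution \cite{Tate} of $R$ over $\gr\tilde Q$ is
\[ R[b_i]\otimes E(\xi_k)\otimes E(e_i)\otimes\Gamma(y_k),\qquad\partial e_i=b_i,\quad\partial y_k=\sum_if_{ki}e_i-\xi_k. \]
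It is an algebra over the chosen resolution of $S$. Tensoring down to $R$ gives $R\otimes\Gamma(y_k)\otimes E(e_i)$ with $\partial y_k=dx_k$, and $\gr\tilde A$ acts by multiplication by the $e_i$.
\end{proof}

Let $K(m)=k(m)[v_m^{-1}]$. The following is the analogue for $B$ of computations in \cite[\S3]{AuR} and \cite{ACH}.

\begin{cor}\label{cor:Km}
For $1\le m\le n$, the images of the monomials in $d\ell_1,\dots,d\ell_{n-m}\in\pi_*A$ form a $K(m)_*$-basis of $\THH_*(B;K(m))$.
\end{cor}

\begin{proof}
Invert $v_m$ in the spectral sequence of $\nu k(m)\wedge_{\nu B}\tilde X$. By Lemma \ref{lem:fiber}, the initial page is the exterior algebra over $K(m)_*$ on $d\ell_1,\dots,d\ell_{n-m}$. These monomials come from the spectral sequence of $\tilde A$, which collapses. So they are permanent cycles, and the localized spectral sequence collapses too.
\end{proof}

\section{Topological Hochschild homology with $k(m)$ coefficients}

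In this section $1\le m\le n$ and $v=v_m$, so that $|v|=2p^m-2$.

\subsection{The Bockstein spectral sequence}

For a $B$-module $M$, the cofiber sequence $\Sigma^{|v|}k(m)\to k(m)\to H\F_p$ gives a singly graded Bockstein spectral sequence $E^r(M)$. It has $E^1(M)=\pi_*(H\F_p\wedge_BM)$, and $d^r$ has degree $-r|v|-1$. Write $E^r=E^r(X)$.

The $P(v)$-module $\THH_*(B;k(m))$ is bounded below and of finite type, so it is a sum of cyclic modules. A basis of $E^\infty$ indexes the free summands. A basis of the image of $d^r$ indexes the summands $P_r(v)$.

\begin{lem}\label{lem:BSS}
Each $(E^r,d^r)$ is a differential Hopf algebra. In particular, $d^r$ takes primitives to primitives.
\end{lem}

\begin{proof}
The tower of multiples of $v$ is the Whitehead tower of $k(m)$, which is an algebra in filtered $B$-modules. Since $B$ is $E_3$, the category of $B$-modules is braided monoidal. We therefore get pairings
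\[ E^r(M)\otimes E^r(M')\longrightarrow E^r(M\wedge_BM') \]
that satisfy the Leibniz rule. The product of two layers of the tower is a suspension of a $B$-module map $H\F_p\wedge_BH\F_p\to H\F_p$, and such a map is determined by its effect on $\pi_0$. So for $r=1$ the pairing is the K\"unneth isomorphism. By induction it is an isomorphism for all $r$.

The product of $X$ and the map $\psi$ of Lemma \ref{lem:hopf} now give a product and a coproduct on each $E^r$, both commuting with $d^r$. The Hopf algebra identities hold on $E^1$ and pass to homology.
\end{proof}

\begin{lem}\label{lem:survive}
The vector space $E^\infty$ is finite dimensional, and none of $\lambda_1,\dots,\lambda_{n-m}$ is ever a boundary.
\end{lem}

\begin{proof}
The first assertion follows from Corollary \ref{cor:Km}. For the second, let $i\le n-m$. In degrees below $|\lambda_i|$, the page $E^1$ is spanned by monomials in $\lambda_1,\dots,\lambda_{i-1}$. By induction on the degree, $\THH_*(B;k(m))$ is spanned over $P(v)$ in those degrees by the corresponding monomials in $d\ell_1,\dots,d\ell_{i-1}$. If $\lambda_i$ were a boundary, then $d\ell_i$ would be a multiple of $v$ plus a $v$-power torsion class. After inverting $v$ it would lie in the span of those monomials, contrary to Corollary \ref{cor:Km}.
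\end{proof}

\subsection{The differentials}

Set $r(s)=0$ for $s\le0$. For $s\ge1$, define
\[ r(s)=p^{n-m+s}+r(s-m-1),\qquad\lambda_{n+s+1}=\lambda_{n-m+s}\,\mu^{(p-1)p^{s-1}}. \]
By induction, $r(s)>r(s-1)$ for $s\ge1$, and for all $j\ge1$ we have
\begin{equation}\label{eq:deg}
|\lambda_j|=2p^j-1-r(j-n-1)|v|.
\end{equation}
The next theorem is the conjecture stated at the end of \cite{ACH}, with a misprint in the exponent of $\mu$ corrected.

\begin{thm}\label{thm:km}
Let $B$ be an $E_3$ form of $\tBP{n}$ at any prime, and let $1\le m\le n$. There is an isomorphism of $P(v)$-modules
\[ \THH_*(B;k(m))\cong E(\lambda_1,\dots,\lambda_{n-m})\otimes\bigl(P(v)\oplus T^n_m\bigr), \]
where
\begin{equation}\label{eq:Tm}
T^n_m=\bigoplus_{s\ge1}\bigoplus_{j=0}^{p-2}P_{r(s)}(v)\otimes E(\lambda_{n-m+s+1},\dots,\lambda_{n+s})\otimes P(\mu^{p^s})\{\lambda_{n-m+s}\mu^{jp^{s-1}}\}.
\end{equation}
\end{thm}

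\begin{proof}
Put $x=\mu^{p^{s-1}}$, of degree $2p^{n+s}$. We prove by induction on $s\ge1$ that
\begin{equation}\label{eq:page}
E^{r(s-1)+1}=E^{r(s)}=E(\lambda_1,\dots,\lambda_{n-m})\otimes E(\lambda_{n-m+s},\dots,\lambda_{n+s})\otimes P(x),
\end{equation}
that the displayed generators are primitive, and that $d^{r(s)}$ kills the exterior generators and sends $x$ to a unit multiple of $\lambda_{n-m+s}$.

Suppose that $E^{r(s-1)+1}$ has the stated form, as it does for $s=1$. Some later differential is nonzero, because $E^\infty$ is finite dimensional. Let $d^r$ be the first one. The even primitives of $E^r$ have degree at least $|x|$, which exceeds the degree of every exterior generator. By Lemma \ref{lem:BSS}, $d^r$ kills the exterior generators. So $d^rx$ is a nonzero linear combination of exterior generators. By \eqref{eq:deg}, the generator $\lambda_j$ can occur only if
\[ r|v|=2(p^{n+s}-p^j)+r(j-n-1)|v|. \]
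This forces $p^m-1$ to divide $p^{n+s-j}-1$, so $m$ divides $n+s-j$. There are three cases.
\begin{itemize}
\item If $j=n+s$, then $r=r(s-1)$, which is excluded.
\item If $j=n-m+s$, then $r=r(s)$.
\item If $j\le n-m$, then $r>r(s)$, since $|\lambda_j|<|\lambda_{n-m+s}|$. No other generator can then occur in $d^rx$, so $\lambda_j$ is a boundary. This contradicts Lemma \ref{lem:survive}.
\end{itemize}
Hence $r=r(s)$ and $d^rx$ is a unit multiple of $\lambda_{n-m+s}$.

The homology of the differential Hopf algebra $E(\lambda_{n-m+s})\otimes P(x)$ is $E(\lambda_{n+s+1})\otimes P(x^p)$. The class $x^p$ is primitive, and so is $\lambda_{n+s+1}$, which has the least positive degree in this Hopf algebra. This completes the induction.

It follows that $E^\infty=E(\lambda_1,\dots,\lambda_{n-m})$. The image of $d^{r(s)}$ is free over $P(x^p)$ and the remaining exterior generators, on the classes $\lambda_{n-m+s}x^j$ with $0\le j\le p-2$. This gives \eqref{eq:Tm}.
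\end{proof}

\section{Integral topological Hochschild homology}

We now compute $\pi_*X$ by descent. We determine the $E_2$-page in low and in high cohomological degrees by separate arguments, and then show that the spectral sequence collapses.

\subsection{The descent spectral sequence}

Consider the cosimplicial $B$-module
\[ Y^\bullet=X\wedge_A\MU^{\wedge_A(\bullet+1)}, \]
and let $C$ be the normalized cochain complex of $\pi_*Y^\bullet$. The fiber of $A\to\MU$ is $3$-connective, so there is a strongly convergent spectral sequence of $R$-modules
\begin{equation}\label{eq:descent}
E_2^{w,t}=H^w(C)_t\Longrightarrow\pi_{t-w}X.
\end{equation}
We grade $K_q$ internally by giving $x_k\in G$ and $da_k\in F_R$ degree $2k+2$.

\begin{lem}\label{lem:filt}
The complex $C$ consists of free $R$-modules of finite type, concentrated in even internal degrees. It has an increasing filtration $C_{\le q}$, finite in each internal degree, with $H^w(\gr_qC)\cong H^w(K_q)$. For $A$ in place of $X$, the $E_2$-page is $\Lambda^*_SF$, and $A\to X$ induces the natural map to $\bigoplus_qH^q(K_q)$.
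\end{lem}

\begin{proof}
Use Proposition \ref{prop:model} to form $\tilde Y^\bullet=\tilde X\wedge_{\tilde A}\nu\MU^{\wedge_{\tilde A}(\bullet+1)}$. Its associated graded object is the descent diagram of $\bigoplus K_q$ along $\Lambda_S^*F\to S$. In cosimplicial degree $w$ its homology is
\[ \Gamma^*G\otimes_R(\Gamma^*F_R)^{\otimes w}, \]
where $G$ and each copy of $F_R$ have homological degree $2$. This is free and even, so the spectral sequence of $\tilde Y^w$ collapses. We obtain a filtration of $\pi_*Y^\bullet$ in which $\gr_q$ is the part of homological degree $2q$.

The algebra $\Lambda^*_SF$ and its module $\bigoplus K_q$ carry an additional grading by $q$, in which $F$ and $G$ have weight one. In weight $q$, the homology of the descent diagram lies entirely in homological degree $2q$. The algebraic descent spectral sequence in that weight therefore lies on one line. It converges because the augmentation ideal has positive weight. So $H^w(\gr_qC)$ is the homology of $K_q$ in homological degree $2q-w$, which is $H^w(K_q)$. The same argument applies to $\tilde A$, and is natural for $\tilde A\to\tilde X$.
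\end{proof}

\begin{prop}\label{prop:low}
For $w\le n$ we have $H^w(C)\cong\Omega^w$, and the map from the $E_2$-page for $A$ is surjective in these degrees. The inclusion $C_{\le n}\subset C$ induces an isomorphism from $H^*(C_{\le n})$ onto $H^{\le n}(C)$. The module $H^{n+1}(C)$ is $\fm$-power torsion.
\end{prop}

\begin{proof}
Consider the spectral sequence of the filtration in Lemma \ref{lem:filt}. Its differentials raise $w$ by one and lower $q$. By Proposition \ref{prop:koszul}, its only term in a degree $w\le n$ is $H^w(K_w)=\Omega^w$. This term supports no differential, because $K_q$ vanishes in degree $w+1$ for $q\le w$. It is not hit, because the only term in degree $w-1$ has $q=w-1$. The same description applies to $C_{\le n}$, which has no terms with $w>n$. The terms with $w=n+1$ are $\fm$-power torsion by Proposition \ref{prop:koszul}(1).
\end{proof}

For $E_3$-$\MU$-algebra forms, the computation modulo $\fm$ in the next proof is \cite[Proposition 6.1.6]{HW}.

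\begin{prop}\label{prop:high}
We have $H^w(C)=0$ for $w>n+1$. The module $H^{n+1}(C)$ is minimally generated by one element in each total degree $|\lambda_1\cdots\lambda_{n+1}\mu^j|$, for $j\ge0$.
\end{prop}

\begin{proof}
Since $\pi_*Y^\bullet$ is free over $R$, the complex $C/\fm C$ is the descent complex of the $A$-module $Z=\THH(B;H\F_p)$. Write $F/(p,S_{>0})F=F'\oplus F''$, where $F'$ is spanned by $d\ell_1,\dots,d\ell_{n+1}$ and $F''$ by the other $da_k$. By Lemma \ref{lem:hopf}(2), $\pi_*A$ acts on $\pi_*Z$ through $\Lambda^*F'$, and $\pi_*Z=P(\mu)\otimes\Lambda^*F'$.

The K\"unneth spectral sequence for $Z\wedge_A\MU^{\wedge_A(w+1)}$ thus starts with
\[ P(\mu)\otimes\Gamma^*F''\otimes\Gamma^*(F'\oplus F'')^{\otimes w}. \]
This is even, so the spectral sequence collapses. Hence $C/\fm C$ has a filtration whose associated graded complex is the cobar complex of the comodule $P(\mu)\otimes\Gamma^*F''$ over $\Gamma^*F'\otimes\Gamma^*F''$. The cohomology of that cobar complex is $P(\mu)\otimes\Lambda^*F'$, with $F'$ in cohomological degree one. This is an upper bound for $H^*(C/\fm C)$. The bound is attained, because descent converges to $\pi_*Z$, which has the same dimension in each total degree.

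Splitting off contractible summands replaces $C$ by a minimal complex of free modules, with $w$th term $R\otimes H^w(C/\fm C)$ in the sense that its generators correspond to a basis of $H^w(C/\fm C)$. This complex ends in degree $n+1$, and both assertions follow.
\end{proof}

\subsection{The homotopy groups}

\begin{thm}\label{thm:main}
Let $B$ be an $E_3$ form of $\tBP{n}$ at any prime. The spectral sequence \eqref{eq:descent} collapses, and there is an isomorphism of $R$-modules
\[ \THH_*(B)\cong\Omega\oplus T,\qquad T=\Sigma^{-n-1}H^{n+1}(C). \]
The module $T$ is $\fm$-power torsion and lies in degrees congruent to $n+1$ modulo $2$. It is minimally generated by one element in each degree $|\lambda_1\cdots\lambda_{n+1}\mu^j|$, for $j\ge0$. The quotient $\THH_*(B)/T$ is isomorphic to $\Omega$ as a ring.
\end{thm}

\begin{proof}
The $E_2$-page for $A$ is free over $\Z_{(p)}$ and has the same finite rank as $\pi_*A$ in each total degree. So the spectral sequence for $A$ collapses. By Proposition \ref{prop:low}, every class of \eqref{eq:descent} with $w\le n$ is then a permanent cycle. By Proposition \ref{prop:high}, the classes with $w=n+1$ have no targets. Thus \eqref{eq:descent} collapses.

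The last stage of the filtration of $\pi_*X$ is $T$. The quotient $\pi_*X/T$ has associated graded module $\Omega$, so it is torsion-free, and $\pi_*A$ surjects onto it.

The ring map $\pi_*A\to\pi_*X$ kills $I$. It also kills $dI$, by naturality of $\sigma$. So it factors through $\Lambda^*_RL$. The modules $\Lambda^qL$ with $q>n$ are torsion. By Proposition \ref{prop:koszul}(3), we get $R$-linear maps
\[ \Omega\cong\bigoplus_{q\le n}\Lambda^qL\longrightarrow\pi_*X\longrightarrow\pi_*X/T \]
with surjective composite. In each degree the source and target are free $\Z_{(p)}$-modules of the same finite rank. So the composite is an isomorphism. It is multiplicative, since it is induced by a ring map out of $\Lambda_R^*L$. The remaining assertions follow from Lemma \ref{lem:filt} and Propositions \ref{prop:low} and \ref{prop:high}.
\end{proof}

\begin{thm}\label{thm:length}
Put $z_j=z^{2p^j}$. Then
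\[ \sum_t\len(T_t)\,z^{t+n+1}=\sum_{j>n}\frac{z_j}{1-z_j}\prod_{i=1}^n\frac{z_i-z_j}{1-z^{2p^i-2}}. \]
\end{thm}

\begin{proof}
For a graded complex $M$ with finite total cohomology in each internal degree, let
\[ \chi(M)=\sum_{w,t}(-1)^w\len H^w(M)_t\,z^t. \]
This is additive in short exact sequences. By Propositions \ref{prop:low} and \ref{prop:high}, the only cohomology of $C/C_{\le n}$ is $H^{n+1}(C)$. So the series we want is $(-1)^{n+1}\sum_{q>n}\chi(K_q)$.

Filter $K_q$ by the degree of the coefficient in $R$. By \eqref{eq:tri}, the associated graded complex is $R\otimes K^0_q$, where $K_q^0$ is the Koszul complex over $\Z_{(p)}$ of the diagonal map $x_k\mapsto u_k\,da_k$. The indices for which $u_k$ is a unit contribute nothing to cohomology. Hence
\[ \bigoplus_qK^0_q\simeq E(d\ell_1,\dots,d\ell_n)\otimes\bigotimes_{j>n}\Bigl(\Z_{(p)}\oplus\bigoplus_{a\ge1}M_{j,a}\Bigr). \]
Here $M_{j,a}$ is the complex $\Z_{(p)}\xrightarrow{p}\Z_{(p)}$ in cohomological degrees $0$ and $1$, with weight $q=a$ and internal degree $2ap^j$.

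For $q>n$, every summand involves at least one $M_{j,a}$ and so has finite cohomology. A tensor product of two or more of them has $\chi=0$. Summing over the monomials in $d\ell_1,\dots,d\ell_n$ gives
\[ (-1)^{n+1}\sum_{q>n}\chi(K^0_q)=\sum_{j>n}\ \sum_{U\subset\{1,\dots,n\}}(-1)^{n-|U|}\,\frac{z_j^{\,n+1-|U|}}{1-z_j}\prod_{i\in U}z_i=\sum_{j>n}\frac{z_j}{1-z_j}\prod_{i=1}^n(z_i-z_j). \]
It remains to multiply by the Poincar\'e series of $R$.
\end{proof}

\begin{cor}\label{cor:En}
Let $n\ge1$ and $E=B[v_n^{-1}]$. Then $\THH_*(E)\cong\Omega[v_n^{-1}]$ is a flat $E_*$-module. If $n\ge2$, no suspension of $L_1E$ is a retract of $\THH(E)$ or of the cofiber of $E\to\THH(E)$.
\end{cor}

\begin{proof}
We have $\THH(E)\simeq X[v_n^{-1}]$, so the first assertion follows from Theorem \ref{thm:main} and Proposition \ref{prop:koszul}. Both spectra in the second assertion therefore have torsion-free homotopy groups. For $n\ge2$, however, $\pi_*L_1E$ contains a shifted copy of the nonzero torsion module $E_*/(p^\infty,v_1^\infty)$.
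\end{proof}

\begin{rem}
The splitting of $\THH(E(n))$ conjectured in \cite{AuR} has a suspension of $L_1E(n)$ as a summand when $n\ge2$, so it fails for the forms above. For $n=2$, a splitting of this shape is asserted under an $E_3$ hypothesis in Theorem 5.4 of the arXiv version of \cite{AuR}. The proof there concludes that a map into a chromatic pullback is null because its two components are null. This omits the Mayer--Vietoris boundary term. The $K(i)$-local computations of \cite{AuR} are consistent with ours.
\end{rem}

\section{The torsion module}

In this section $n\ge1$ and $B$ is an $E_3$-$\MU$-algebra form of $\tBP{n}$, oriented by its unit. We identify $\pi_*Y^0=\THH_*(B/\MU)$ with a subring of $B_*BU$. This makes the $E_2$-page of \eqref{eq:descent} explicit.

\subsection{An explicit complex}

Let $W=R[\beta_1,\beta_2,\dots]$ with $|\beta_k|=2k$, and put $\beta_0=1$ and $\beta(x)=\sum_k\beta_kx^k$. Define $s_k\in W$ by
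\[ \sum_{k\ge1}s_kx^k=x\beta'(x)/\beta(x), \]
so that $W\otimes\Q=(R\otimes\Q)[s_1,s_2,\dots]$. Regard the logarithm coefficients $a_k$ as elements of $R\otimes\Q$, and consider the $R$-linear derivations
\[ \theta_0=\sum_{k\ge0}(k+1)a_k\frac{\partial}{\partial s_{k+1}},\qquad\theta_i=\sum_{k\ge1}\frac{\partial a_k}{\partial v_i}\frac{\partial}{\partial s_{k+1}}\quad(1\le i\le n). \]
Let
\[ D=\{f\in W:\theta_0f=\dots=\theta_nf=0\}. \]
Define operators $c_k$ on $W$ by requiring $\sum_kc_ku^k\colon W\to W[u]$ to be the $R$-algebra map with $\beta_j\mapsto\beta_j+u\beta_{j-1}$. This map translates each $s_k$ by $\pm u^k$. So the $c_k$ commute with each other and with the $\theta_i$, and they preserve $D$. We obtain a complex of $R$-modules
\begin{equation}\label{eq:complex}
\Bigl(D\otimes E(\varepsilon_2,\varepsilon_3,\dots),\ \sum_{k\ge2}c_k\varepsilon_k\Bigr),\qquad|\varepsilon_k|=2k-1.
\end{equation}

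\subsection{Identification with the descent complex}

The Thom isomorphism $N\simeq\MU\wedge BU_+$ is an equivalence of augmented $E_\infty$-$\MU$-algebras, and it sends $b_k$ to the standard generator $\beta_k$. Two bar constructions and Bott periodicity give $\MU\wedge_A\MU\simeq\MU\wedge BSU_+$. The coproduct that governs descent corresponds to the diagonal of $BSU$. Put
\[ V=\pi_*(B\wedge_A\MU)=B_*BSU\ \subset\ B_*BU=W. \]
Double suspension gives a map $\sigma^2\colon F_R\to V$.

\begin{lem}\label{lem:bott}
Up to an overall sign, $\sigma^2(da_k)=s_{k+1}-(k+1)a_ks_1$. Moreover, $V=W\cap\ker\theta_0$.
\end{lem}

\begin{proof}
The double suspension is induced by the Bott map. On $\mathbb{CP}^1\times\mathbb{CP}^\infty$ this map classifies $(\mathcal L_1-1)(\mathcal L_2-1)$, where the $\mathcal L_i$ are the canonical line bundles. So $\sum_{k\ge1}\sigma^2(b_k)x^k$ is, up to sign, the coefficient of $y$ in $\beta(x+_By)/(\beta(x)\beta(y))$, where $+_B$ is the formal group law. This coefficient is
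\[ \frac{\beta'(x)}{\beta(x)\log'(x)}-\beta_1. \]
Multiplying by $x\log'(x)$ and using \eqref{eq:dlog} gives the formula.

The classes $\sigma^2(da_k)$ are polynomial generators of $V\otimes\Q$, so $V\otimes\Q=\ker\theta_0$. Since $BSU$ is a retract of $BU$ as a space, $V$ is a summand of $W$. The second assertion follows.
\end{proof}

\begin{prop}\label{prop:D}
The augmentation $X\to B$ induces an isomorphism of $\pi_*Y^0$ onto $D\subset V$, compatible with the coactions of $\MU_*BSU$.
\end{prop}

\begin{proof}
The description \eqref{eq:bar} now holds in $\MU$-modules, so both copies of $B$ are $Q'$-modules through an $E_2$ map $Q'\to B$. We may therefore form $B\wedge_QB$, its descent diagram, and their filtered models in the category of $E_1$ rings. The multiplication $B\wedge_QB\to B$ is $A$-linear, and it induces a filtered map of comodule algebras
\[ \epsilon\colon\pi_*Y^0\longrightarrow V. \]
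By the proof of Lemma \ref{lem:filt}, $\gr\epsilon$ is a ring map $\Gamma^*G\to\Gamma^*F_R$. The equation $\partial y_k=dx_k$ shows that it is $\pm d$ in weight one. Both rings are torsion-free, so $\gr\epsilon=\Gamma^*(\pm d)$.

Since $n\ge1$, Lemma \ref{lem:fiber} applies to the fraction field of $R/p$. It shows that $\gr\epsilon$ is injective modulo $p$. Hence $\epsilon$ is injective and has torsion-free cokernel. Its image is therefore determined by its rationalization.

Rationally, $\pi_*Y^0$ is generated as a ring by its filtration one part, since this holds for $\Gamma^*G$. The filtration one part of $V$ is $R\oplus\sigma^2F_R$, and $\epsilon$ maps that of $\pi_*Y^0$ onto $R\oplus\sigma^2(dG)$. So the rationalized image of $\epsilon$ is the subalgebra of $V\otimes\Q=\operatorname{Sym}(\sigma^2F_R\otimes\Q)$ generated by $\sigma^2(dG)$.

By Lemma \ref{lem:bott}, for $1\le i\le n$ the restriction of $\theta_i$ to $\sigma^2F_R\otimes\Q$ is, up to sign, the projection to $L\otimes\Q=\Omega^1_{R\otimes\Q/\Q}$ followed by contraction with $\partial/\partial v_i$. That projection is split surjective with kernel $dG\otimes\Q$. So the subalgebra is the common kernel of $\theta_1,\dots,\theta_n$ in $V\otimes\Q$. Its intersection with $V$ is $D$.
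\end{proof}

\begin{thm}\label{thm:complex}
Let $B$ be an $E_3$-$\MU$-algebra form of $\tBP{n}$ at any prime, with $n\ge1$. Then $\THH_*(B)$ is isomorphic, as a graded $R$-module, to the cohomology of \eqref{eq:complex}. The cohomology in exterior degree $w$ is $\Omega^w$ for $w\le n$, is $T$ for $w=n+1$, and is zero otherwise.
\end{thm}

\begin{proof}
Since $\MU_*BSU$ is free over $S$, Proposition \ref{prop:D} identifies $C$ with the cobar complex of the $\MU_*BSU$-comodule $D$. The dual algebra is $\MU^*BSU=S[[c_2,c_3,\dots]]$. So the cohomology of $C$ is computed by the Koszul complex for the cap products with the Chern classes $c_2,c_3,\dots$.

The total Chern class is multiplicative, and it restricts to $1+ux$ on $\mathbb{CP}^\infty$. Capping with it is therefore the algebra map of $W$ with $\beta_j\mapsto\beta_j+u\beta_{j-1}$. Thus the Koszul complex is \eqref{eq:complex}. The result now follows from Propositions \ref{prop:low} and \ref{prop:high} and Theorem \ref{thm:main}.
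\end{proof}

\end{document}
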